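\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{{\varepsilon}}
\newcommand{\GG}{{\Gamma}}
\newcommand{\ka}{{\kappa}}
\newcommand{\la}{{\lambda}}
\newcommand{\pa}{{\partial}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\proofend}{$\Box$\bigskip}
\def\proof{\paragraph{Proof.}}

\begin{document}

\title{On convex centro-affine curves and almost periodicity of the higher KdV flows}
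\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Convex curves and their flows}

The starting point of this paper is \cite{Tab18}. There S.~Tabachnikov realizes the B\"acklund transformation of the KdV equation as a map $\GG\mapsto a\GG+c\GG'$ on closed centro-affine plane curves, and shows that it preserves the KdV flows and their integrals. We use the same map in $\R^n$ to solve the periodic Cauchy problem for the higher KdV (Gelfand--Dickey) equations on convex curves, and we determine the long-time behavior of the solutions.

Fix $n\ge2$, and let square brackets with $n$ vector arguments denote the determinant. A {\it centro-affine curve} is a smooth map $\GG:\R\to\R^n$ such that $[\GG,\GG',\ldots,\GG^{(n-1)}]=1$ and $\GG(x+\pi)$ is the image of $\GG(x)$ under a fixed linear map, the monodromy. Its coordinates span the kernel of an operator
$$
L=\pa^n+u_2\pa^{n-2}+\ldots+u_n,\qquad \pa=d/dx,
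$$
with real smooth $\pi$-periodic coefficients. The space $\LL$ of these operators is the space of curves modulo $\SL(n,\R)$. We give it the $C^\infty$ topology, in which bounded sets are precompact.

Put $\sigma=(-1)^{n-1}$, and count zeros with multiplicity. A curve, and its operator, is called {\it convex} in either of two cases:
\begin{itemize}
\item {\it closed convex}: the monodromy is $\sigma\Id$, and every non-zero solution of $Ly=0$ has fewer than $n$ zeros in $[0,\pi)$;
\item {\it twisted convex}: every non-zero solution has fewer than $n$ zeros in $\R$.
\end{itemize}
In both cases the projectivized curve meets each hyperplane at most $n-1$ times. For $n=2$, the closed convex curves are the curves of \cite{Tab18}; for $n=3$, they are parameterized ovals in the projective plane. The basic example is the rational normal curve $\GG_0$, whose coordinates span the forms of degree $n-1$ in $\cos x,\sin x$. Denote its operator by $L_0$.

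We use the standard calculus of pseudo-differential symbols, see \cite{Di}. The subscript $+$ denotes the differential part. The trace $\Tr$ is the integral over a period of the coefficient of $\pa^{-1}$; it vanishes on commutators. Let $Q=L^{1/n}$ and $P_m=(Q^m)_+$. The flows and their integrals are
\begin{equation}\label{GD}
\dot L=X_m(L):=P_mL-LP_m,\qquad H_m=\Tr Q^m,\qquad m=1,2,\ldots
\end{equation}
The curves evolve by $\dot\GG=P_m\GG$, see \cite{TW}. The flow $X_1$ is the parameter shift, and $H_1=\frac1n\int u_2\,dx$.

Identify the space $V_L(\la)=\ker(L-\la)$ with $\C^n$ by the Cauchy data at $0$, and let $M(\la)$ be the shift by $\pi$ on it. The {\it spectral curve} is given by $\det(w-M(\la))=0$. An {\it intertwiner} is a family of linear maps $V_L(\la)\to V_{\tilde L}(\la)$, holomorphic in $\la$ and commuting with the shift. Along a solution of (\ref{GD}), the equation $\dot y=P_my$ defines invertible entire intertwiners, which we call the {\it transport}. In particular, the spectral curve is conserved.

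Our main result, Theorems \ref{global} and \ref{ap}, is as follows.

\medskip
\noindent{\it For all $n$ and $m$, and for every convex initial condition, equation (\ref{GD}) has a unique smooth solution, defined for all time. This solution remains convex, and it is almost periodic in time.}
\medskip

For $n=2$ this is due to McKean and Trubowitz \cite{MT}. For $n\ge3$ the operator $L$ is not self-adjoint in general, and solutions may blow up. There are finite-gap solutions \cite{Kr}, and a scattering theory on the line \cite{BDT}. The case $n=3$, $m=2$ is the Boussinesq equation. McKean \cite{Mc} integrated it on the circle for small data, and its modified version is among the equations solved globally by Gr\"unrock \cite{Gr}. It is also the continuous limit of the pentagram map, whose orbits are quasi-periodic for almost all closed convex polygons \cite{OST1,OST2}. For general $n$, we know of no earlier result on global existence or almost periodicity for large periodic data that are not finite-gap.

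The a priori estimates come from an extremal property of $\GG_0$. The same analysis proves a conjecture of Tabachnikov \cite{Tab11} and extends it to all dimensions (Theorem \ref{areal}).

\begin{remark}
{\rm It is not enough to assume that the curve is closed. Let $n=3$, $m=2$, and take the doubly traversed conic, with the operator $\pa^3+16\pa$. Put $a_\pm=\sqrt5\pm1$. The function $f=\sum_\pm\exp(ia_\pm x-a_\pm^2t)$ solves the heat equation and is an eigenfunction with a non-zero eigenvalue. The Darboux--Crum transformation \cite{MS} with the kernel spanned by $f,\bar f$ gives a solution of (\ref{GD}) that consists of closed curves and has
$$
u_2=16+3\,\pa^2\log\big(a_++a_-E^2+2\sqrt5E\cos2x\big),\qquad E=e^{4\sqrt5\,t}.
$$
It is smooth for $t<0$ and blows up at $t=0$.}
\end{remark}

\section{Two extremal properties of the rational normal curve}

Let us recall P\'olya's factorization, see \cite{Co}. Let $y_1,\ldots,y_n$ be a basis of $\ker L$, let $W_k$ be the Wronskian of $y_1,\ldots,y_k$, and set $W_0=1$. On an interval where no $W_k$ vanishes, one has
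\begin{equation}\label{miura}
L=(\pa-h_n)\cdots(\pa-h_1),\qquad h_k=(\log|W_k/W_{k-1}|)',\qquad \sum h_k=0,
\end{equation}
and a non-zero combination of $y_1,\ldots,y_k$ has fewer than $k$ zeros there. Expanding the product gives
\begin{equation}\label{u2}
u_2=-\frac12\sum h_k^2-\frac12\sum(n+1-2k)h_k'.
\end{equation}
We also need Jacobi's identity
\begin{equation}\label{jac}
\left(\frac{W(y_1,\ldots,y_{k-1},y_{k+1})}{W_k}\right)'=\frac{W_{k-1}W_{k+1}}{W_k^2}=:v_k.
\end{equation}

If $L$ is twisted convex then, by Hartman's theorem \cite{Ha,Co}, there is a basis such that no $W_k$ vanishes on $\R$ and $y_k/y_{k+1}\to0$ at $+\infty$. The last property determines the flag of this basis, so the flag is invariant under the shift by $\pi$. Hence {\it the twisted convex operators are exactly the products (\ref{miura}) with real periodic $h_k$.} For them,
\begin{equation}\label{entw}
-\int_0^\pi u_2\,dx=\frac12\int_0^\pi\sum h_k^2\,dx.
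\end{equation}

Now let the monodromy be $\sigma\Id$, and use the basis $y_j=x^{n-j}+O(x^n)$. The superscript $0$ refers to $L_0$.

\begin{lemma}\label{crit}
The ratios $W_k/W_k^0$ are smooth periodic functions of the form $1+O(x^2)$. The operator $L$ is convex if and only if they are all positive.
\end{lemma}

\proof
The span of $y_1,\ldots,y_k$ consists of the solutions vanishing to order at least $n-k$ at $0$. For $L_0$, these are $\sin^{n-k}x$ times the forms of degree $k-1$. Hence $W_k^0$ is a multiple of $\sin^{k(n-k)}x$. Since $L$ has no term $\pa^{n-1}$, one has $y_j=x^{n-j}(1+O(x^2))$ for all $j$. This gives the first claim.

If $W_k(x)=0$ with $0<x<\pi$, then some solution has $n-k$ zeros at $0$ and $k$ zeros at $x$, so $L$ is not convex. If there are no such $k$ and $x$, then a solution with a zero of order $p\ge0$ at $0$ is a combination of $y_1,\ldots,y_{n-p}$, and it has fewer than $n-p$ zeros in $(0,\pi)$.
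\proofend

For a closed convex curve, write
$$
W_k=W_k^0e^{\phi_k},\qquad \eta_k=\phi_k'-\phi_{k-1}',\qquad \alpha_k=2\phi_k-\phi_{k-1}-\phi_{k+1}.
$$
Here $\phi_0=\phi_n=0$. Then $h_k=(n+1-2k)\cot x+\eta_k$ and $v_k=v_k^0e^{-\alpha_k}$, where $v_k^0$ is a multiple of $\sin^{-2}x$.

\begin{proposition}\label{energy}
For a closed convex curve,
$$
\int_0^\pi\Big(\frac{n^3-n}6-u_2\Big)dx=\frac12\int_0^\pi\sum\eta_k^2\,dx+\sum_{k=1}^{n-1}k(n-k)\int_0^\pi\frac{e^{-\alpha_k}-1+\alpha_k}{\sin^2x}\,dx.
$$
\end{proposition}

All terms on the right are non-negative, so $\GG_0$ maximizes $\int u_2\,dx$. For $n=2$, this is Schwartz's inequality for the Schwarzian derivative, see \cite{Tab11}.

\proof
Substitute $h_k$ in (\ref{u2}), and use the identities $\sum(n+1-2k)^2=(n^3-n)/3$ and $\sum(n+1-2k)\eta_k=\sum k(n-k)\alpha_k'$. Integrating the term with $\cot x$ by parts, we obtain the stated formula with the numerators $\alpha_k$.

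The quotient differentiated in (\ref{jac}) is periodic. It has a simple pole at $0$, with the same residue for $L$ and $L_0$. Thus $v_k-v_k^0$ is the derivative of a smooth periodic function, and $\int_0^\pi(e^{-\alpha_k}-1)\sin^{-2}x\,dx=0$.
\proofend

\begin{lemma}\label{persist}
Let $L_s$ be a path in $\LL$. Assume that the kernels have real bases that depend continuously on $s$ and have the same monodromy matrix. If one $L_s$ is convex, then all of them are convex, of the same kind.
\end{lemma}

\proof
In the closed case, the condition of Lemma \ref{crit} is open in $s$. It is also closed, because Proposition \ref{energy} bounds the functions $\phi_k$ in terms of $\int u_2\,dx$.

In the twisted case, we may assume that the monodromy matrix is triangular and that no $W_k$ vanishes for one value of $s$. The last condition is open. When it holds, (\ref{entw}) bounds the ratio of the maximum of $|W_k|$ on $[0,\pi]$ to its minimum. The Wronskian of independent solutions cannot vanish identically, so the condition is closed.
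\proofend

\paragraph{Average volumes.}
It is conjectured in \cite{Tab11} that, for $n=2$ and $0<\theta<\pi$, every closed curve of our class satisfies
\begin{equation}\label{conj}
\frac1\pi\int_0^\pi[\GG(x),\GG(x+\theta)]\,dx\ge\sin\theta,
\end{equation}
and it is proved there that the central ellipses are local minima. For any $n$, consider the symmetric periodic function
$$
\rho(x_1,\ldots,x_n)=\frac{[\GG(x_1),\ldots,\GG(x_n)]}{[\GG_0(x_1),\ldots,\GG_0(x_n)]},
$$
extended to coinciding points by continuity. By Jensen's inequality, the next theorem implies (\ref{conj}).

\begin{theorem}\label{areal}
For every closed convex curve and all $x_1,\ldots,x_n$, one has
$$
\int_0^\pi\log\rho(x_1+x,\ldots,x_n+x)\,dx\ge0.
$$
If the $x_i$ are not all congruent mod $\pi$, equality holds only for $L=L_0$.
\end{theorem}

\proof
Let $0<x_1<\ldots<x_n<\pi$. In $\det(y_j(x_i))$, divide the $i$th row by $y_1(x_i)$, subtract consecutive rows, and write the differences as integrals of $(y_j/y_1)'$. Repeating this gives the classical formula
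$$
\det(y_j(x_i))=\prod_iy_1(x_i)\int\prod_{k=1}^{n-1}\prod_{i=1}^{n-k}v_k(x_i^k)\,dx_i^k.
$$
The integral is over the interlacing arrays $x_i^{k-1}\le x_i^k\le x_{i+1}^{k-1}$ with $x_i^0=x_i$.

For $L_0$, the measure in this integral is uniform in the variables $-\cot x_i^k$. Let $H$ be a unitarily invariant random Hermitian matrix with the eigenvalues $-\cot x_i$, and let $H^{(k)}$ be its corner of size $n-k$. The eigenvalues of the corners are uniformly distributed over the interlacing arrays \cite{Ba}. Denoting the eigenvalues of $H^{(k)}$ by $-\cot x_i^k$, we obtain
\begin{equation}\label{expect}
\rho(x_1,\ldots,x_n)={\mathbb E}\exp\Big(\sum_i\phi_1(x_i)-\sum_{k\ge1}\sum_i\alpha_k(x_i^k)\Big).
\end{equation}
By continuity, this also holds for coinciding points. Thus $\log\rho$ is at least the expectation of the exponent.

Shifting all points by $x$ replaces $H$ by $i(1+\zeta U)(1-\zeta U)^{-1}$, where $\zeta=e^{2ix}$ and $U=(H-i)(H+i)^{-1}$. For $|\zeta|<1$ this matrix is holomorphic in $\zeta$ and has positive imaginary part; at $\zeta=0$ it equals $i\Id$. Hence, for ${\rm Im}\,z<0$, the mean of ${\rm tr}\,(H^{(k)}-z)^{-1}$ over $x$ is $(n-k)/(i-z)$. This is $n-k$ times the Stieltjes transform of the Cauchy distribution, the law of $-\cot x$. Therefore, on average over $x$, the points of each level $k$ are uniformly distributed in $(0,\pi)$. (This is Aleksandrov's spectral averaging argument.) So the integral of the exponent over $x$ is
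$$
\int_0^\pi\Big(n\phi_1-\sum(n-k)\alpha_k\Big)dx=0,
$$
since the integrand vanishes identically. This proves the inequality.

In the case of equality, the exponent in (\ref{expect}) is constant on the set of interlacing arrays, for almost every shift. The entry $x_i^k$ ranges over $[x_i,x_{i+k}]$, and the entries for which this interval is not a point vary independently in the relative interior of this set. Hence every $\alpha_k$ is constant between the smallest and the largest of the shifted points, taken in $(0,\pi)$. These open intervals cover $(0,\pi)$. Since $\alpha_k(0)=0$, all $\alpha_k$ and $\phi_k$ vanish.
\proofend

Here is an affine counterpart of Schoenberg's isoperimetric inequality \cite{Sch}. For $d=1$, it is Blaschke's affine isoperimetric inequality.

\begin{corollary}
Consider smooth closed curves $\gamma\subset\R^{2d}$ that meet each hyperplane at most $2d$ times, with multiplicity, and have a given affine length. The volume of the convex hull is minimal exactly for affine images of $(\cos t,\sin t,\ldots,\cos dt,\sin dt)$.
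\end{corollary}

\proof
Rescale so that the affine length is $\pi$, and use the affine parameter. Then, after a reflection if needed, $\GG=(1,\gamma)$ is a closed convex centro-affine curve. Schoenberg's volume formula \cite{Sch}, with the origin at an arbitrary point $\gamma(x_0)$, reads
$$
{\rm Vol}=\frac1{d!\,(2d)!}\int_{[0,\pi]^d}[\GG(x_0),\GG(x_1),\GG'(x_1),\ldots,\GG(x_d),\GG'(x_d)]\,dx_1\cdots dx_d.
$$
The integrand is $\rho(x_0,x_1,x_1,\ldots,x_d,x_d)$ times the integrand for $\GG_0$, which is non-negative and invariant under simultaneous shifts. Average over $x_0$, and apply Theorem \ref{areal} and Jensen's inequality.
\proofend

\section{B\"acklund transformations and global existence}

We start with the a priori estimate.

\begin{proposition}\label{compact}
For any constants $C_m$, the convex operators of either kind that satisfy $|H_m|\le C_m$ for all $m$ form a compact set.
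\end{proposition}

\proof
Let $N\ge2n$ be a multiple of $n$, and let $m=2N-1$. Give $u_j^{(p)}$ the weight $j+p$, and $h_k^{(p)}$ the weight $1+p$. The density of $H_m$ is a differential polynomial of weight $2N$, and its linear terms integrate to zero.

First we compute the quadratic part of $H_m$. Write $L=\pa^n+B$ with $B=\sum_{\xi\in2\Z}e^{i\xi x}B_\xi(\pa)$. Since $dH_m=\frac mn\Tr(Q^{m-n}dL)$, the quadratic part is $\frac m{2n}\Tr(BP)$, where $P$ is the term of $Q^{m-n}$ linear in $B$. The operators $Q^{m-n}$ and $L$ commute, whence
$$
P_\xi(k)=\frac{(k+i\xi)^{m-n}-k^{m-n}}{(k+i\xi)^n-k^n}\,B_\xi(k),\qquad\xi\ne0.
$$
The component with $\xi=0$ is a polynomial, and it does not contribute. Therefore $\Tr(BP)$ is $\pi$ times the sum of the finite residues of the functions $B_{-\xi}(k+i\xi)P_\xi(k)$.

The denominator has $n-1$ distinct roots, each a fixed non-zero multiple of $\xi$. At such a root, $k+i\xi=\bar k$ and $k^n$ is real, so the residue equals $\frac1n|k|^{2N-2n}|B_\xi(k)|^2$. The polynomial $B_\xi$ has degree at most $n-2$, so it is determined by its values at these roots. It follows that the quadratic part of $H_m$ is at least a positive multiple of
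$$
Z^2:=\sum_j\|u_j^{(N-j)}\|_{L^2}^2.
$$
In the terms of degree three or more, we integrate by parts until each factor has weight at most $N$.

Cover the circle by two arcs $I$ of length $\pi/2$. On each of them we have a factorization (\ref{miura}) with $\|h\|_{L^2(I)}$ bounded in terms of $C_1$. In the twisted case this is (\ref{entw}). In the closed case, apply Proposition \ref{energy} with the base point opposite to $I$.

Let $s=N-1$ and $Y=1+\|h\|_{H^s(I)}$. The Gagliardo--Nirenberg inequalities on $I$ give
$$
\|h^{(p)}\|_{L^2}\le CY^{p/s}\quad(p\le s),\qquad \|h^{(p)}\|_{L^\infty}\le CY^{(p+1/2)/s}\quad(p<s).
$$
Hence a monomial in $h$ of weight $N$ and degree at least two has $L^2$ norm at most $CY^{1-1/(2s)}$. A monomial of weight $2N$ and degree at least three, with at most $s$ derivatives on each factor, has $L^1$ norm at most $CY^{2-1/(2s)}$.

By (\ref{miura}), $u_j=-\sum_k\binom{n-k}{j-1}h_k^{(j-1)}$ plus non-linear terms, where $j=1,\ldots,n$ and $u_1=0$. This system is triangular. Thus $h^{(s)}$ is a linear combination of the $u_j^{(N-j)}$ plus non-linear terms of weight $N$, and so $Y\le C(1+Z)$. Then
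$$
Z^2\le C|H_m|+C(1+Z)^{2-1/(2s)}.
$$
This bounds $Z$ and $Y$. Since $N$ is arbitrarily large, our set is bounded in $\LL$. It is closed: in the twisted case one can pass to a limit in $h$, and in the closed case one uses Lemma \ref{crit} and the bound on $\phi_k$.
\proofend

From now on, $K$ denotes the set of convex operators of one kind with a given spectral curve and given values of all $H_m$. It is compact. By Lemma \ref{persist}, a smooth solution of (\ref{GD}) that starts in $K$ stays in $K$.

\paragraph{Bloch solutions.}
Let $\omega=e^{2\pi i/n}$. Call $\ka_0\ne0$ {\it resonant} if $(1-\omega^j)\ka_0\in2i\Z$ for some $0<j<n$. Then $\omega^j\ka_0=\bar\ka_0$, so $j$ is unique. The resonant points are equally spaced on $n-1$ non-real lines through the origin.

Fix a small $\delta=\delta(n)>0$. Call $R$ {\it admissible} if no resonant point has modulus within $4\delta$ of $R$; there are arbitrarily large admissible $R$. For a large admissible $R_0$, let $\cG$ be the region $|\ka|\ge R_0$ with the open $\delta$-discs about the resonant points removed. For $y\in V_L(\ka^n)$, define functions $Z_0,\ldots,Z_{n-1}$ by
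$$
y^{(p)}=\sum_l(\omega^l\ka)^pZ_l,\qquad 0\le p<n.
$$

\begin{lemma}\label{bloch}
The following holds uniformly on a bounded subset of $\LL$, provided $R_0$ is large enough.

{\rm(a)} For $\ka\in\cG$ there is a unique $\psi_\ka\in V_L(\ka^n)$ with $\psi_\ka(0)=1$ whose ratios $Z_l/Z_0$, $l\ne0$, are periodic and small. These ratios are $O(1/\ka)$. The function $\psi_\ka$ has no zeros; it is holomorphic in $\ka$, continuous in $L$, and real for real $\ka$. One has an asymptotic expansion in $C^\infty$
\begin{equation}\label{exp}
\frac{\psi_\ka'}{\psi_\ka}\sim\ka+\sum_{p\ge1}r_p\ka^{-p},\qquad\text{where }\ \pa=Q+\sum_{p\ge1}r_pQ^{-p},
\end{equation}
and $P_m\psi_\ka/\psi_\ka=\ka^m+O(1/\ka)$.

{\rm(b)} Let $\ka_0$ be resonant, $|\ka_0|>R_0$. The plane spanned by $\psi_\ka$ and $\psi_{\omega^j\ka}$ extends holomorphically to the disc $|\ka-\ka_0|\le2\delta$. The pair $Z=(Z_0,Z_j)$ gives coordinates on it, and $Z'=(\diag(\ka,\omega^j\ka)+O(1/\ka))Z$.

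{\rm(c)} If $L$ and $\tilde L$ have the same spectral curve, then $\psi_\ka$ and $\tilde\psi_\ka$ are eigenvectors of the shift with the same eigenvalue. Every intertwiner takes $\psi_\ka$ to a multiple of $\tilde\psi_\ka$.
\end{lemma}

\proof
The vector $(Z_l)$ satisfies a linear system with the matrix $\ka\diag(\omega^l)+O(1/\ka)$. Let $J=\{0\}$ in case (a), and $J=\{0,j\}$ in case (b). A family of subspaces $Z_l=\sum_{p\in J}z_{lp}(x)Z_p$, $l\notin J$, is invariant under this system if and only if
$$
z_{lp}'-\ka(\omega^l-\omega^p)z_{lp}=\ka^{-1}F_{lp}(z,u,\ka^{-1})
$$
for certain polynomials $F_{lp}$. On periodic functions, the left side is a Fourier multiplier whose inverse is bounded uniformly in the stated range of $\ka$. So there is a unique solution in the unit ball of the algebra of absolutely convergent Fourier series. It is holomorphic in $\ka$ and is $O(1/\ka)$. Differentiating the equation, and absorbing the highest derivative on the right, we get the same bound for each derivative of $z$. Uniqueness implies the reality in (a), and it identifies the plane in (b) with the span of the two lines. Solving the equation for the undifferentiated term on the left and iterating, we obtain a full asymptotic expansion.

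Write $Q=S\pa S^{-1}$ with $S=1+s_1\pa^{-1}+\ldots$, where the coefficients need not be periodic. The formal series $Se^{\ka x}$ is an eigenfunction of $Q$ with the eigenvalue $\ka$, so it satisfies the formulas in (a). The equation $L\psi=\ka^n\psi$ determines the series $\psi'/\psi=\ka+\ldots$ uniquely. Hence these formulas hold for $\psi_\ka$.

The shift multiplies $\psi_\ka$ by $w(\ka)=e^{\pi\ka}(1+O(1/\ka))$. Far out on a generic ray, the numbers $w(\omega^l\ka)$ are the $n$ eigenvalues of $M(\ka^n)$, and they are distinguished by their moduli. This gives $w=\tilde w$ there. By analyticity, $w=\tilde w$ in $\cG$, and this eigenvalue is simple outside a discrete set. This implies (c).
\proofend

\paragraph{The transformations $T_c$.}
For small real $c\ne0$, put $\ka=-1/c$ and
$$
D=a+c\pa,\qquad a=-c\,\psi_\ka'/\psi_\ka=1+O(c^2).
$$
Since $D\psi_\ka=0$, the operator $L-\ka^n$ is divisible by $D$ on the right. Hence
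$$
T_cL:=DLD^{-1}\in\LL.
$$
The map $D:V_L(\la)\to V_{T_cL}(\la)$ is an intertwiner. Its determinant is $1-\la/\ka^n$, because $W(Dy_1,\ldots,Dy_n)=c^nW(\psi_\ka,y_1,\ldots,y_n)/\psi_\ka$. Thus $a\GG+c\GG'$ is again a centro-affine curve. For $n=2$, this is the transformation of \cite{Tab18}.

\begin{lemma}\label{back}
For small $|c|$, the map $T_c$ is a homeomorphism of $K$, and $T_c^{\pm1}$ take solutions of (\ref{GD}) in $K$ to solutions.
\end{lemma}

\proof
Let $L^\dagger=(-1)^nL^*$ and $L^-=(T_{-c}L^\dagger)^\dagger$. Then $L^-=(b+c\pa)^{-1}L(b+c\pa)$, where $b=1+O(c^2)$ and $b+c\pa$ divides $L^--\ka^n$ on the right. By the uniqueness in Lemma \ref{bloch}(a), $T_cL^-=L$. By symmetry, $L\mapsto L^-$ is the inverse of $T_c$.

Both maps preserve the traces $H_m$ and the spectral curve. As $c\to0$, they tend to the identity, and so does the isomorphism of the kernels given by $D$. Lemma \ref{persist}, with $c$ as the parameter, shows that they preserve convexity.

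Let $L(t)$ solve (\ref{GD}), and let $\psi$ be the transport of $\psi_\ka$. By Lemma \ref{bloch}(c), $D\psi=0$ for all $t$, so $(\dot D+DP_m)\psi=0$. Hence $\tilde P=(\dot D+DP_m)D^{-1}$ is a differential operator. It differs from $DQ^mD^{-1}$ by a symbol of negative order, so it is the operator $P_m$ of $\tilde L=DLD^{-1}$. Finally, $d\tilde L/dt=\tilde P\tilde L-\tilde L\tilde P$. The claim for $T_c^{-1}$ follows, since $\dagger$ takes $X_m$ to $\pm X_m$.
\proofend

Formally, a B\"acklund transformation is a Miwa shift of all the times of the hierarchy, see \cite{AvM}. One can isolate a single time by taking a finite difference. Fix $m$, and consider the composition, in any fixed order,
$$
\TT_\eps=\prod_{j=1}^m(T_{j\eps})^{N_j},\qquad N_j=(-1)^{j-1}\binom mj.
$$

\begin{lemma}\label{euler}
Let $\tau=(m-1)!\,\eps^m$. Uniformly on $K$, in every $C^k$ norm,
$$
\TT_\eps^{\pm1}L=L\pm\tau X_m(L)+O(\eps\tau).
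$$
\end{lemma}

\proof
By (\ref{exp}), all our maps have asymptotic expansions in $\eps$, so we may compute with formal power series. One has
$$
D=c\Big(Q-\ka+\sum r_p(Q^{-p}-\ka^{-p})\Big)=S\,(1+cQ),
$$
where
$$
S=1-\sum_{p\ge l\ge1}(-c)^l\,r_p\,Q^{l-p-1}.
$$
The coefficients of the series $S-1$ have negative order. The new root is $\tilde Q=SQS^{-1}$, and $D^{-1}=S^{-1}(1+c\tilde Q)^{-1}$. Composing such steps, we find that $\TT_\eps L={\cal D}L{\cal D}^{-1}$ with
$$
{\cal D}={\cal S}\prod_j(1+j\eps Q)^{N_j}={\cal S}\big(1+\tau Q^m+O(\eps^{m+1})\big).
$$
Here the coefficients of ${\cal D}$ are differential operators, and those of ${\cal S}-1$ have negative order. Comparing the coefficients gives ${\cal D}=1+\tau P_m+O(\eps^{m+1})$. The inverse map is treated in the same way.
\proofend

\begin{theorem}\label{global}
For every convex $L$ and every $m$, equation (\ref{GD}) has a unique smooth solution with $L(0)=L$. It exists for all $t\in\R$, stays in the compact set $K$ containing $L$, and is given by
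\begin{equation}\label{limit}
L(t)=\lim_{\eps\to+0}\TT_\eps^{\lfloor t/\tau\rfloor}L.
\end{equation}
The resulting flows on convex operators are continuous, and they commute.
\end{theorem}

Approximation by maps that commute with the flow is in the spirit of the method of Killip and Vi\c san \cite{KV}.

\proof
The iterates of $\TT_\eps$ stay in $K$. By Lemma \ref{euler}, they form an Euler scheme for (\ref{GD}) with the step $\tau$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a global solution in $K$.

Let $L(t)$ be any smooth solution with $L(0)=L$. It lies in $K$. By Lemma \ref{back}, the function $F_\eps(s,t)=\TT_\eps^{\lfloor s/\tau\rfloor}L(t)$ solves (\ref{GD}) in $t$. Every sequence $\eps\to0$ therefore has a subsequence along which $F_\eps$ converges to a function $F$ with $\pa_sF=\pa_tF=X_m(F)$. Hence $F(t,0)=F(0,t)=L(t)$. This proves (\ref{limit}), and with it uniqueness.

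Continuity follows from uniqueness and Proposition \ref{compact}. By (\ref{limit}) and Lemma \ref{back}, each flow takes the trajectories of any other flow to its trajectories. So the flows commute.
\proofend

\section{The spectral curve and almost periodicity}

Compactness alone does not give almost periodicity, because singular points of the spectral curve may produce homoclinic orbits. We show that such a point would also produce an unbounded family of convex operators with the same integrals. Related restrictions on spectral curves are known for regular real finite-gap solutions \cite{DN} and for dimer models \cite{KO}.

Put $A(\la)=M(\la)$ in the twisted case, and $A(\la)=(\sigma M(\la)-\Id)/\la$ in the closed case. The subscript $\la$ denotes the derivative.

\begin{lemma}\label{iso}
Let $L$ be convex and $\la_0\in\C$, with $\la_0\ne0$ in the twisted case. Let $v$ and $l$ be right and left eigenvectors of $A(\la_0)$ with the same eigenvalue $\mu$, taken real if both $\la_0$ and $\mu$ are real. Then $lv$ and $lA_\la(\la_0)v$ are not both zero.
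\end{lemma}

\proof
We first recall the binary Darboux transformation, cf.\ \cite{MS}. Let $\langle z,y\rangle$ be the Lagrange form, so that $\langle z,y\rangle'=zLy-yL^*z$. Suppose that a row $\Psi$, a column $\Phi$, an invertible matrix function $\Omega$ and a constant diagonal matrix $\Lambda$ satisfy
\begin{equation}\label{data}
L\Psi=\Psi\Lambda,\quad L^*\Phi=\Lambda\Phi,\quad\Omega'=\Phi\Psi,\quad\langle\Phi,\Psi\rangle=\Omega\Lambda-\Lambda\Omega.
\end{equation}
Put $\hat\Psi=\Psi\Omega^{-1}$, $B=1-\hat\Psi\pa^{-1}\Phi$, and $\hat L=(BLB^{-1})_+$. The equality $(\hat LB)_+=(BL)_+$ means that
$$
\hat L(f-\hat\Psi F)=Lf-\hat\Psi\langle\Phi,f\rangle-(\hat L\hat\Psi)F\quad\text{whenever }F'=\Phi f.
$$
Taking $f=\Psi$, $F=\Omega$ gives $\hat L\hat\Psi=\hat\Psi\Lambda$. It follows that
\begin{equation}\label{hat}
\hat L=BLB^{-1},\qquad\hat u_2=u_2+n(\log\det\Omega)''.
\end{equation}
It also follows that, if $\la$ is not an eigenvalue of $\Lambda$, then
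$$
y\mapsto\hat y=y-\hat\Psi F,\qquad F=(\la-\Lambda)^{-1}\langle\Phi,y\rangle,
$$
maps $V_L(\la)$ to $V_{\hat L}(\la)$. This map is injective: if $\hat y=0$, then $\Omega^{-1}F$ is constant, and $y$ is a combination of the entries of $\Psi$, whence $y=0$.

Now assume that $lv=lA_\la v=0$. Let $\psi\in V_L(\la_0)$ have the Cauchy data $v$, and let $\varphi$ be the solution of $L^*\varphi=\la_0\varphi$ with $\langle\varphi,\cdot\rangle|_{x=0}=l$. The shift multiplies $\psi$ by a number $w$, and $\varphi$ by $w^{-1}$. Differentiating the Lagrange identity in $\la$, we get
\begin{equation}\label{lagr}
\int_0^\pi\varphi y\,dx=w^{-1}\,lM_\la(\la_0)y,\qquad y\in V_L(\la_0).
\end{equation}
In particular, the function $p=s+\int_0^x\varphi\psi$ is periodic; here $s$ is a real parameter.

If $\la_0$ and $\mu$ are real, take $\Psi=\psi$, $\Phi=\varphi$, $\Lambda=\la_0$, $\Omega=p$. Otherwise take
$$
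\Psi=(\psi,\bar\psi),\quad\Phi=\begin{pmatrix}\varphi\\ \bar\varphi\end{pmatrix},\quad\Lambda=\diag(\la_0,\bar\la_0),\quad\Omega=\begin{pmatrix}p&q\\ \bar q&\bar p\end{pmatrix}.
$$
Here $q$ is the following primitive of $\varphi\bar\psi$. If $\la_0$ is not real, $q=\langle\varphi,\bar\psi\rangle/(\bar\la_0-\la_0)$. If $\la_0$ is real and $\mu$ is not, then $l\bar v=0$, and we set $q(0)=lA_\la\bar v/(\bar\mu-\mu)$.

In all cases (\ref{data}) holds. The shift multiplies $q$ by $\bar w/w$; for real $\la_0$ this follows from (\ref{lagr}). Therefore $\det\Omega$ and the coefficients of $B$ are real and periodic. For large $s$ one has $\det\Omega>0$, while $\det\Omega(0)\le0$ for $s=0$. Let $s_0$ be the largest $s$ for which $\det\Omega$ has a zero. We obtain a path $\hat L_s\in\LL$, $s_0<s\le\infty$, with $\hat L_\infty=L$. By (\ref{hat}), all $H_m$ are constant on it.

We claim that Lemma \ref{persist} applies to this path. If $\la_0\ne0$, use the map $y\mapsto\hat y$ at $\la=0$, which commutes with the shift. If $\la_0=0$, then $L$ is closed, and we need to check that $\hat L_s$ is closed too. Let $\mathbf v$ and $\mathbf l$ be the matrices formed by the eigenvectors that define $\Psi$ and $\Phi$, and let $\boldsymbol\mu$ be the diagonal matrix of their eigenvalues. Then $\mathbf l\mathbf v=0$. Put
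$$
S=\Omega(0)^{-1},\qquad G=\Id+\la^{-1}\mathbf vS\mathbf l,
$$
and let $Y$ be the row of fundamental solutions of $L-\la$. Its image is $\hat Y=Y-\hat\Psi(\la^{-1}\mathbf l+\int_0^x\Phi Y)$. The residue of $\hat YG$ at $\la=0$ is $-\hat\Psi\mathbf l+\hat\Psi\Omega(0)S\mathbf l=0$. So $\hat YG$ is entire. It tends to $Y$ as $s\to\infty$, so it is a basis of solutions at $\la=0$ for large $s$. Its monodromy is $\sigma(\Id+\la G^{-1}AG)$. The polar part of $G^{-1}AG$ is
$$
\la^{-1}\mathbf vS\big(\Omega(0)\boldsymbol\mu-\boldsymbol\mu\Omega(0)-\mathbf lA_\la(0)\mathbf v\big)S\mathbf l,
$$
which vanishes by our assumption and the choice of $q(0)$. Thus $\hat L_s$ has the monodromy $\sigma\Id$ for large $s$, and by analyticity for all $s>s_0$.

So all $\hat L_s$ are convex. By Proposition \ref{compact} and (\ref{hat}), $(\log\det\Omega)''$ stays bounded as $s\to s_0$. The same then holds for the ratio of the maximum of $\det\Omega$ to its minimum. Hence $\det\Omega\equiv0$ for $s=s_0$.

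This is impossible. In the scalar case it would give $\varphi\psi\equiv0$. In the matrix case, $\Omega$ would have rank one on some interval, with smooth null vectors $\Omega e=0$ and $e^*\Omega=0$. Differentiation gives $(e^*\Phi)(\Psi e)=0$, so one of the factors vanishes on a subinterval. If $\Psi e=0$, then $\Omega e'=0$, the direction of $e$ is constant, and $\psi,\bar\psi$ are proportional. They are not, since $(\la_0,\mu)\ne(\bar\la_0,\bar\mu)$. The case $e^*\Phi=0$ is the same, with $\varphi$ in place of $\psi$.
\proofend

Next we compare two operators from $K$, first over a large disc and then near the resonant points.

\begin{lemma}\label{central}
Fix $L\in K$ and a closed disc in the $\la$-plane. For $\tilde L\in K$ close to $L$, there is an intertwiner $U:V_L(\la)\to V_{\tilde L}(\la)$ over this disc that tends uniformly to $\Id$ as $\tilde L\to L$.
\end{lemma}

\proof
Let $\mu$ be an eigenvalue of $A(\la_0)$, and let $d$ be the dimension of its eigenspace. In the twisted case with $\la_0=0$, the eigenvalues are real and $d=1$: otherwise some real eigenfunction of the shift would have a zero, and hence infinitely many. In the other cases we apply Lemma \ref{iso} to the two bilinear forms $lv$ and $lA_\la v$ on the eigenspaces.

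If $d=1$, then $(\la_0,\mu)$ is a smooth point of the curve $\det(\mu-A(\la))=0$, since the gradient of this determinant is a non-zero multiple of $(-lA_\la v,lv)$. If $d\ge2$, the point is singular. For $d\ge3$, or for $d=2$ at a non-real point, the two forms have a common zero with $l,v\ne0$, which is excluded. So $d=2$, the point is real, and every non-zero real combination of the two forms is non-degenerate. The non-degeneracy of $lv$ means that there are no Jordan blocks. Thus the respective spectral block of $A(\la)$ is $\mu+(\la-\la_0)A_1(\la)$, where the $2\times2$ matrix $A_1(\la_0)$ has non-real eigenvalues.

In each case the block, or the matrix $A_1$, has a cyclic vector at $\la_0$. Which case occurs is determined by the spectral curve, so it is the same for $\tilde L$. Two matrices with cyclic vectors and the same characteristic polynomial are conjugated by the map that matches the cyclic bases. Doing this in each block, we obtain an intertwiner near $\la_0$ that tends to $\Id$ as $\tilde L\to L$.

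The intertwiners are the sections of a holomorphic subbundle $E_{\tilde L}$ of the trivial bundle of matrices over $\C$. The local result shows that $E_{\tilde L}\to E_L$ uniformly over the disc. Choose a holomorphic complement to $E_L$, and project the section $\Id$ to $E_{\tilde L}$ along it.
\proofend

\begin{lemma}\label{res}
Let $L,\tilde L\in K$, and let $\ka_0$ be a large resonant point. Over the disc $|\ka-\ka_0|\le2\delta$, there is an intertwiner between the planes of Lemma \ref{bloch}(b) with the matrix $\diag(1,e^{i\theta})+O(1/\ka_0)$, where $\theta$ is a real constant. The estimate is uniform in $L,\tilde L$.
\end{lemma}

\proof
Divide the shift on the plane by the real number $e^{\pi\ka_0}$, and take its traceless part $N$. By Lemma \ref{bloch}(b),
$$
N=\begin{pmatrix}\zeta&\beta\\ \gamma&-\zeta\end{pmatrix},\qquad 2\zeta=e^{\pi(\ka-\ka_0)}-e^{\pi\omega^j(\ka-\ka_0)}+O(1/\ka_0),
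$$
and $\beta,\gamma=O(1/\ka_0)$. On the line $\R\ka_0$ the number $\ka^n$ is real, and complex conjugation of solutions interchanges $Z_0$ and $Z_j$. So $\zeta$ is imaginary and $\gamma=\bar\beta$ on this line. The same holds for $\tilde N$. By Lemma \ref{bloch}(c), the two shifts have the same trace, and the scalar matrices $N^2$ and $\tilde N^2$ are equal.

By Rouch\'e's theorem, $\zeta+\tilde\zeta$ has exactly one zero in the disc. By symmetry, it lies on the line. At this point $|\beta|=|\tilde\beta|$, so $\beta=e^{i\theta}\tilde\beta$ and $\tilde\gamma=e^{i\theta}\gamma$ for some $\theta$. Put $X=\diag(1,-e^{i\theta})$ and
$$
U=\frac{\tilde NX+XN}{\zeta+\tilde\zeta}=\begin{pmatrix}1&0\\0&e^{i\theta}\end{pmatrix}+\frac1{\zeta+\tilde\zeta}\begin{pmatrix}0&\beta-e^{i\theta}\tilde\beta\\ \tilde\gamma-e^{i\theta}\gamma&0\end{pmatrix}.
$$
Then $U$ is holomorphic and $\tilde NU=UN$. The estimate holds on the boundary circle, and hence in the disc.
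\proofend

\begin{theorem}\label{ap}
Fix a small $c$. The group generated by all the flows (\ref{GD}) and by $T_c$ acts equicontinuously on $K$. In particular, every convex solution $L(t)$ is an almost periodic function of $t$ with values in $C^\infty$, and the sequence of iterates $T_c^pL$ is almost periodic. The closure of the orbit of $L$ under the flows is a compact connected abelian group, on which they act by translations.
\end{theorem}

The idea is that two operators from $K$ differ by transition functions on the spectral curve, and these functions do not change in time, cf.\ \cite{SW}.

\proof
Fix $L\in K$ and a large admissible $R>2/|c|$. Let $g$ be any composition of the flows and of non-negative powers of $T_c$. Unless stated otherwise, the constants below do not depend on $g$ and $R$.

Consider the central disc $|\ka|\le R$ and the discs of radius $2\delta$ about the resonant points outside it. The {\it collar} of a disc is the annulus of width $\delta$ along its boundary. The small discs come in conjugate pairs. For $\tilde L\in K$ close to $L$, take an intertwiner $U$ over the central disc from Lemma \ref{central}, and one for each pair from Lemma \ref{res}. On the collars, $U\psi_\ka=\chi(\ka)\tilde\psi_\ka$. If $\tilde L$ is close enough to $L$, depending on $R$, then on each collar
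\begin{equation}\label{chi}
\chi=\chi_0+O(1/\ka),
\end{equation}
where $\chi_0$ is a constant of modulus one, equal to $1$ on the central collar.

Compose the transports and the maps $D$ along $g$. We obtain intertwiners ${\cal U}:V_L\to V_{gL}$ and $\tilde{\cal U}:V_{\tilde L}\to V_{g\tilde L}$. They multiply the normalized Bloch solutions by factors $\nu(\ka)$ and $\tilde\nu(\ka)$. By Lemma \ref{bloch}(a), a flow contributes the factor $\exp(t\ka^m+O(t/\ka))$, and $T_c$ contributes $a(0)+c\psi_\ka'(0)$. Therefore $f=\tilde\nu/\nu$ is holomorphic in the part $|\ka|\ge R-\delta$ of $\cG$, and $f\to1$ at infinity, at a rate that may depend on $g$. Let $\|f\|$ be the supremum of $|f|$ outside our discs; it is finite.

The intertwiners $U^g=\tilde{\cal U}U{\cal U}^{-1}$ are holomorphic over the same discs as $U$. For the flows this is clear. For $T_c$, the map $D^{-1}$ has a simple pole at $\la=(-c)^{-n}$, and its residue takes values in the line of $\psi_{-1/c}$. The map $U$ takes this line to the kernel of $\tilde D$, so the pole cancels. On the collars, $U^g$ multiplies the Bloch solutions by $\chi f$.

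Consider the functional $y\mapsto(U^gy)(0)$. Over the central disc it has the form $\sum_{p<n}b_p(\la)y^{(p)}(0)$, that is,
$$
\sum_lb(\omega^l\ka)Z_l(0),\qquad b(\ka)=\sum_pb_p(\ka^n)\ka^p.
$$
Applying it to the Bloch solution of $gL$, we find that $\chi f=b+O(1/\ka)\max|b|$ on the central collar. Over a pair of small discs, the functional is a combination of $Z_0(0)$ and $Z_j(0)$ with holomorphic coefficients. Applying it to the two Bloch solutions gives the same relation on both collars, with $b$ holomorphic in the two discs and the maximum taken over both.

By the maximum principle and (\ref{chi}), $\max|b|\le C\|f\|$ in each case. Thus, on each collar, $f$ differs from the function $b/\chi_0$, holomorphic in the whole disc, by at most $C\|f\|/|\ka|$.

Write the Cauchy formula for $f-1$ at a point $\ka$ outside the discs, integrating over the inner circles of the collars. The integrals over large admissible circles tend to zero, and the functions $b/\chi_0$ contribute nothing. Hence
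$$
|f(\ka)-1|\le C\|f\|\Big(\frac{\log R}R+\sum_{|\ka_0|>R}\frac1{|\ka_0|\,|\ka-\ka_0|}\Big)\le CR^{-1/2}\|f\|,
$$
where the sum is over the resonant points, and the last step is the Cauchy--Schwarz inequality. For large $R$, this gives $\|f\|\le2$ and $f=1+O(R^{-1/2})$, uniformly in $g$.

It follows that $b=1+O(R^{-1/2})$ in the central disc. The numbers $b_p(0)$ are Taylor coefficients of $b$, so
$$
|(U^gy)(0)-y(0)|\le CR^{-1/2}\sum_{p<n}|y^{(p)}(0)|,\qquad y\in\ker gL.
$$
Composing $g$ with the parameter shifts, we get the same estimate at every point $x$. Thus each solution of $gL$ with unit Cauchy data is within $CR^{-1/2}$ of a solution of $g\tilde L$ on $[0,\pi]$.

Now let $\tilde L_i\to L$, and let $g_iL$ and $g_i\tilde L_i$ converge. Since $R$ is arbitrarily large, the two limits have the same kernel, so they coincide. As $K$ is compact, the family of the maps $g$ is equicontinuous at every point, and hence uniformly.

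Let $d$ be a metric on $K$. The metric $\sup_gd(gL,g\tilde L)$ defines the same topology, and the flows and $T_c$ do not increase it. A surjective non-expanding map of a compact metric space is an isometry. So our abelian group acts by isometries, and its closure is a compact abelian group. This implies the remaining statements.
\proofend

\begin{remark}
{\rm Theorem \ref{ap} concerns operators, that is, curves up to $\SL(n,\R)$. We have not constructed action-angle coordinates, and we do not claim that $K$ is the closure of a single orbit.}
\end{remark}

\end{document}
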